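# Parallel repetition fails for entangled games with five players

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every δ > 0 there is a five-player nonlocal game, with finite question and answer sets, whose entangled value is less than 1 although each of its parallel repetitions has entangled value at least 1 − δ. Thus the two-player quantum parallel repetition theorem does not extend to general multiplayer games, even qualitatively. The proof combines a quantum version of the Feige–Verbitsky games with a rigidity theorem that extracts exact finite modules from approximate representations of certain Kazhdan groups.

## 1. Introduction

All games have finite question and answer sets. We write $\omega(G)$ for the classical value and $\omega^*(G)$ for the entangled value, the supremum over finite-dimensional tensor-product strategies. In $G^{\otimes n}$ the players receive $n$ independent instances at once and must win all of them.

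Baziotis, Chatzinikolaou, Todorov and Turowska [BCTT] treat the infinite repetition of a two-player game as one game over Cantor spaces, and identify its value with the limit of the values of $G^{\otimes n}$. The basic question about this limit, for any number of players, is whether it must vanish when the value of $G$ is below 1. The following was known.

- **Two players.** The classical value decays exponentially (Raz [R]). For the entangled value, Yuen [Y] proved polynomial decay. OpenAI [O] proved exponential decay, and Song [So] obtained cubic dependence on the gap; see also Jain [J].
- **Many classical players.** The value always tends to 0 (Verbitsky [V]). Exponential decay is known for special classes, including XOR games [BM].
- **Many entangled players.** Exponential decay is known for special classes, including games with independent questions [CWY]. To my knowledge, it was open whether the value always tends to 0.
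- **Many no-signalling players.** The value need not tend to 0 (Holmgren and Yang [HY]).

We answer the entangled question in the negative.

**Theorem 1.** For every $\delta>0$ there is a five-player game $G$ such that
$$\omega^*(G)<1\qquad\text{and}\qquad \omega^*(G^{\otimes n})\ge 1-\delta\quad\text{for all } n.$$

This follows from two further results. The first shows that the dependence on answer size in two-player quantum parallel repetition cannot be removed. The classical counterpart is due to Feige and Verbitsky [FV].

**Theorem 2.** Given $m,n\ge1$, one can compute a two-player game $H$, whose questions are independent uniform bit strings, such that $\omega^*(H)\le 1-2^{-m-1}$ and $\omega(H^{\otimes n})\ge 1-2^{-m}$.

The second packs an infinite sequence of games into a single finite game.

**Theorem 3.** Let $(H_N)_{N\ge1}$ be a computable sequence of two-player games, where $H_N$ has independent uniform questions in $\{0,1\}^N$ and answers in $\{0,1\}^N$. Suppose $\sup_N\omega^*(H_N)<1$. Then there is a five-player game $G$ with
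$$\omega^*(G)<1\qquad\text{and}\qquad\omega^*(G^{\otimes n})\ge\sup_N\omega(H_N^{\otimes n})\quad\text{for all } n.$$

*Proof of Theorem 1.* Fix $m$ with $2^{-m}\le\delta$. Pad the games of Theorem 2 to computable lengths $N(1)<N(2)<\cdots$. For all other $N$, let $H_N$ always reject. Apply Theorem 3. ∎

In the game of Theorem 3, the players choose $N$ themselves and generate the questions of $H_N$ by measuring their shared state, in the spirit of introspection [JNVWY]. One type of test forces these questions to be uniform and private. The other forces the players to hold a finite module certifying that they have won $H_N$. One player is not told which type of test is being run.

### External results

Besides standard facts, we use two theorems. The second is from a 2026 preprint.

**Theorem EJ** (Ershov and Jaikin-Zapirain [EJ, §6]). Let $R$ be a finitely generated unital ring. There is $c_R>0$ such that, for all $d\ge3$, the Steinberg group $\mathrm{St}_d(R)$ has property (T), with Kazhdan constant at least $c_R/\sqrt d$ for a finite set of generators of the form $x_{ij}(a)$.

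**Theorem ALT** (Alekseev, Liu and Thom [ALT, Theorem B], in the case of Kazhdan groups). Let $\pi$ be a homomorphism from a countable group $\Gamma$ with property (T) to the unitary group of a tracial ultraproduct $\prod_{\mathcal U}M_{d_n}(\mathbb C)$. Then the relative commutant $\pi(\Gamma)'$ equals $\prod_{\mathcal U}A_n$ for some unital $*$-subalgebras $A_n\subseteq M_{d_n}(\mathbb C)$.

We often use the following inequalities for positive matrices, the first being the Powers–Størmer inequality:
$$\|\sqrt\rho-\sqrt\sigma\|_{HS}^2\le\|\rho-\sigma\|_1\le\|\sqrt\rho-\sqrt\sigma\|_{HS}\,\|\sqrt\rho+\sqrt\sigma\|_{HS}.\tag{1}$$
By (1) and Uhlmann's theorem, two bipartite vectors with marginals $\rho,\sigma$ on one side can be brought within squared distance $\|\rho-\sigma\|_1$ by a unitary on the other side.

## 2. Proof of Theorem 2

Fix a pointer length $k\ge1$ and put $L=2^k$. A *pointer tree* of depth 0 is one bit, held by Alice, and its value is that bit. A tree of depth $r+1$ consists of a pointer $p\in[L]$, held by Alice, and $L$ trees of depth $r$ with the roles of Alice and Bob exchanged. Its value is that of the $p$-th subtree.

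For uniform inputs the value $F$ is a uniform bit. Following the pointers makes $F$ public using $r+1$ alternating messages of at most $k$ bits, with Alice speaking first. The next lemma is quantum round elimination, as in [KNTZ].

**Lemma 4.** Suppose entangled players exchange $r$ alternating classical messages of fixed lengths, Bob first, with at most $C$ bits in total. The player whose turn it is then outputs $Z\in\{-1,0,1\}$. On a uniform tree of depth $r$,
$$|\mathbb E\,Z(-1)^F|\le 2r\sqrt{C/L}.$$

*Proof.* For $r=0$, Bob's output is independent of $F$.

For $r>0$, let $Y_1,\dots,Y_L$ be Bob's inputs in the subtrees. Let $\mathsf A$ be Alice's share of the entangled state together with the first message. Her share is independent of the $Y_p$, which are mutually independent. Hence the mutual informations $I_p=I(Y_p:\mathsf A)$ sum to at most $C$.

Fix $p$. Let $\sigma_y$ be the state of $\mathsf A$ given $Y_p=y$, and let $\sigma$ be its average. Since $1-\|\sqrt{\sigma_y}\sqrt\sigma\|_1^2\le D(\sigma_y\|\sigma)$, Uhlmann's theorem gives the following simulation. The players share a purification of $\sigma$. On input $y$, Bob locally turns it into the purified state of the protocol after the first message, with average error at most $2\sqrt{I_p}$ in trace norm. Alice sets her pointer to $p$ and samples her inputs to the other subtrees. They then run the remaining $r-1$ messages.

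This is a protocol of the stated kind for the $p$-th subtree, with roles exchanged. By induction, the original correlation conditional on $p$ has absolute value at most $2(r-1)\sqrt{C/L}+2\sqrt{I_p}$. Average over $p$. ∎

**The game $H$.** Put $T=mn$ and arrange the *levels* $1,\dots,T$ in an array with $n$ rows and $m$ columns. For a large integer $\lambda$, level $l$ uses trees of depth $2l$ and pointer length $k_l=\lambda^{T+1-l}$. Write $F_l$ for their value.

The questions $x=(x_l)$ and $y=(y_l)$ form one uniform tree at every level. Alice answers $(i,u)$ and Bob answers $(i',v)$, where $i,i'\in[n]$ and $u,v$ have the formats of $x,y$. The answers are *valid with index $i$* if $i=i'$ and $(u_l,v_l)=(x_l,y_l)$ for every $l$ in row $i$. Let $b_j$ be the parity of the bits $F_l(u_l,v_l)$ over column $j$. The players win if their answers are valid and not all $b_j$ equal 1.

**The repeated game.** As in [FV], the players use the same $u,v$ in all $n$ instances. They take row $i$ from the $i$-th question, and announce index $i$ in the $i$-th instance. They win all instances with probability $1-2^{-m}$.

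**The single game.** Fix an entangled strategy, an index $i$, and a nonempty set $Y$ of columns. Put
$$\beta_{i,Y}=\mathbb E\Big[1_{\text{valid with index } i}\prod_{j\in Y}(-1)^{b_j}\Big].$$
Choose a level $h$ lying in row $i$ and in a column of $Y$. We build a protocol for a tree of level $h$.

The players sample the rest of their questions privately and run the strategy. With shared randomness they guess the pointer-following transcripts on $(u_l,v_l)$ for all $l>h$. These have total length $c\le T(2T+1)k_h/\lambda$. Each player checks their own messages in the guess. Both checks succeed exactly when the guess is correct, which has probability $2^{-c}$.

In the first two messages, Bob first, each player reports whether this check and their own half of "valid with index $i$" both hold. Starting with the second message, they also follow the pointers of $(u_l,v_l)$ for all $l<h$ in parallel. This ends by message $2h$ and uses at most $C=T(2T+1)\lambda^T+2$ bits.

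If both reports are positive, the output is the product of $(-1)^{F_l(u_l,v_l)}$ over all $l\ne h$ in the columns of $Y$. Otherwise it is 0. The correlation with the true value is $2^{-c}\beta_{i,Y}$. For $\lambda\ge4T(2T+1)$, Lemma 4 gives
$$|\beta_{i,Y}|\le 2^c\cdot4T\sqrt C\,2^{-k_h/2}\le4T\sqrt C\,2^{-\lambda/4}.$$
Choose $\lambda$ so that this is at most $2^{-m-1}/n$. Expand the indicator of "all $b_j=1$" as $2^{-m}\prod_j(1-(-1)^{b_j})$. The winning probability is then at most $1-2^{-m}+2^{-m-1}$. ∎

## 3. Approximate representations yield finite modules

### 3.1 The groups

Let $R$ be a free unital $\mathbb F_2$-algebra on finitely many generators. The *Steinberg relations* on symbols $x_{ij}(a)$, with $i\ne j$ and $a\in R$, are
$$x_{ij}(a)x_{ij}(b)=x_{ij}(a+b),\qquad [x_{ij}(a),x_{jl}(b)]=x_{il}(ab)\quad(i\ne l),$$
$$[x_{ij}(a),x_{kl}(b)]=1\quad(j\ne k,\ i\ne l).$$
With indices in $[d]$ they define $\mathrm{St}_d(R)$. The elementary matrices $e_{ij}(a)$ satisfy them.

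Write $\widehat W=\mathrm{Hom}(W,\mathbb F_2)$, with dual actions $g\xi=\xi\circ g^{-1}$. Let $M$ be a countable left $R$-module. Then $\mathrm{St}_d(R)$ acts on $M^d$ and on the tuples $\xi=(\xi_1,\dots,\xi_d)\in\widehat{M^d}$. The element $x_{ij}(a)$ replaces $\xi_j$ by $\xi_j+\xi_i(a\,\cdot)$. The submodule
$$\mathrm{Null}(\xi)=\{m\in M:\ \xi_i(Rm)=0\text{ for all } i\}$$
is constant on orbits.

**Lemma 5.** Let $d\ge3$. If $\xi$ has an invariant law and $m\notin\mathrm{Null}(\xi)$ almost surely, then $|\mathbb E(-1)^{\xi_1(m)}|\le1/d$.

*Proof.* By permutation symmetry, the event that 1 is the only index $i$ with $\xi_i(Rm)\neq0$ has probability at most $1/d$. Outside this event, let $(j,a)$ be the first pair in a fixed enumeration with $j\ne1$ and $\xi_j(am)=1$. The element $x_{j1}(a)$ preserves the law and the choice of this pair, and it flips $\xi_1(m)$. ∎

It follows, as in Shalom's method [Sh], that $R^d\rtimes\mathrm{St}_d(R)$ has property (T). Indeed, by Theorem EJ an almost invariant unit vector may be assumed fixed by $\mathrm{St}_d(R)$. Its spectral measure on $\widehat{R^d}$ is invariant, and $\xi_1(1)=0$ with probability near 1. By Lemma 5 the measure has an atom at 0, which gives an invariant vector. Passing to the opposite ring gives the same conclusion for row vectors.

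Let $I=[d]$, let $J$ be a four-element set, and let $\mathcal C$ be a finite set of *columns*, all disjoint. Define $\Gamma=\Gamma(\mathcal C)$ by the Steinberg relations on the generators $x_{ij}(a)$ with
$$(i,j)\in I\times I\qquad\text{or}\qquad (i,j)\in(I\cup J)\times(J\cup\mathcal C).$$
Those of the first kind generate $S=\mathrm{St}_d(R)$. Those of the second kind generate a normal subgroup $K$, and $\Gamma=K\rtimes S$. The $x_{ic}(a)$ with $i\in I$ and $c\in\mathcal C$ generate
$$V=\mathrm{Mat}_{I\times\mathcal C}(R)=(R^{\mathcal C})^d.$$
The subgroup $V$ is **central in $K$**, and $S$ acts on it by left multiplication.

Every element of $K$ is a product of boundedly many elements of the subgroups $\langle x_{JJ},x_{iJ}\rangle$, $i\in I$, and $\langle x_{JJ},x_{Jc}\rangle$, $c\in\mathcal C$. To see this, collect factors by blocks and write each $x_{ic}(a)$ as a commutator. Each of these subgroups is a quotient of a row or column version of $R^4\rtimes\mathrm{St}_4(R)$. Hence $K$ has property (T), and so does $\Gamma$.

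For sequences, *whp* means with probability tending to 1. A sequence of finitely supported laws $\nu_n$ on an $S$-set is *almost invariant* if $\|g\nu_n-\nu_n\|_1\to0$ for each $g\in S$.

**Lemma 6.** Let $d\ge4$, let $\xi\in\widehat{M^d}$ have almost invariant law, and fix $m\in M$ and $a\in R$.

(a) The module $M/\mathrm{Null}(\xi)$ is finite whp.

(b) If $\xi_1(m)=0$ whp, then $m\in\mathrm{Null}(\xi)$ whp.

(c) If the implication "$\xi_1(m)=0\Rightarrow\xi_1(aM)=0$" holds whp, then $aM\subseteq\mathbb F_2m+\mathrm{Null}(\xi)$ whp.

*Proof.* Apply property (T) to $\sqrt{\nu_n}\in\ell^2(\widehat{M^d})$. Up to $o(1)$ in total variation, $\nu_n$ is then a mixture of uniform measures on finite orbits.

Each functional $\xi_i(b\,\cdot)$, $b\in R$, is a difference of coordinates of two points in the orbit. So there are finitely many of them, which proves (a). Lemma 5 on each orbit proves (b).

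On an orbit where the conclusion of (c) fails, choose $m'\in aM$ with $m',m+m'\notin\mathrm{Null}(\xi)$. By Fourier expansion and Lemma 5, the event $\xi_1(m)=0$, $\xi_1(m')=1$ has probability at least $(1-3/d)/4$ on this orbit. This proves (c). ∎

### 3.2 A linearity test

For $d\ge5$, the elements $x_{ij}(1)$ generate a copy of $GL_d(\mathbb F_2)$ in $S$ [Mil, §9]. Identify a coordinate subspace $U\subseteq\mathbb F_2^d$ with its set of indices, and put
$$S_U=\langle x_{ij}(a)\in S:\ j\notin U\rangle.$$
The stabiliser of $U$ in $GL_d(\mathbb F_2)$ is generated by the $x_{ij}(1)$ with $j\notin U$ or $i,j\in U$. It therefore normalises $S_U$, so $S_{gU}=gS_Ug^{-1}$ defines $S_U$ for all subspaces. These groups decrease as $U$ grows, and $S_U$ contains the pointwise stabiliser of $U$ in $GL_d(\mathbb F_2)$.

In a unitary representation of $S$, let $E_U$ be the projection onto the $S_U$-fixed vectors.

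**Lemma 7.** If $d$ is large enough in terms of $R$, then in every unitary representation of $S$,
$$\|E_{U'}E_U-E_{U\cap U'}\|\le\tfrac1{100}\qquad\text{whenever }\dim U,\dim U'\le3.$$

*Proof.* After conjugating, both are coordinate subspaces. Put $W=U\cap U'$. Take unit vectors $x,y$ with $E_Ux=x$, $E_Wx=0$ and $E_{U'}y=y$.

Choose $k=\lfloor d/3\rfloor-1$ permutations $\sigma_i$ that fix $U'$ pointwise and send $U\setminus W$ to pairwise disjoint sets. The average $\bar x=k^{-1}\sum_i\sigma_ix$ satisfies $\langle\bar x,y\rangle=\langle x,y\rangle$ and $E_W\bar x=0$. For each $j\notin W$, all but at most one of the vectors $\sigma_ix$ are fixed by all the $x_{pj}(a)$.

Let $S'$ be generated by the $x_{pj}(a)$ with $p,j\notin W$. These move $\bar x$ by at most $2/k$. By Theorem EJ, $\bar x$ is within $2\sqrt d/(c_Rk)$ of the $S'$-fixed vectors.

For $j\notin W$, let $X_j$ be generated by the $x_{pj}(a)$ with $p\in W$. Then $\bar x$ is within $1/k$ of the $X_j$-fixed vectors. The $X_j$ commute, so $\bar x$ is within $\sqrt d/k$ of the vectors fixed by $X=\prod_jX_j$.

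Finally, $S'$ normalises $X$ and $S_W=XS'$. So the two fixed-point projections commute and have product $E_W$. Hence $\|\bar x\|=O_R(d^{-1/2})$. ∎

Fix such a $d$ from now on. Let $S$ act ergodically and trace-preservingly on an abelian tracial von Neumann algebra $(\mathcal Z,\tau)$. On $L^2(\mathcal Z)$ the $E_U$ are conditional expectations, and $E_0=\tau$.

Call a tuple $\phi=(\phi_1,\dots,\phi_d)$ of $\pm1$-valued elements *linear* if
$$x_{kl}(a)\phi_i=\phi_i\quad(l\ne i),\qquad x_{ki}(1)\phi_i=\phi_k\phi_i.\tag{2}$$
Each $S_{\{i\}}$ is a quotient of $R^{d-1}\rtimes\mathrm{St}_{d-1}(R)$, so it has property (T) and is finitely generated. Thus finitely many of the equations (2) imply all of them. Let $\operatorname{def}(\phi)$ be the sum of the $L^2$-errors in these finitely many equations. We use the distance $\max_i\|\phi_i-\phi_i'\|_2$ on tuples.

**Lemma 8.** Let $\mathcal L$ be the group of linear tuples under coordinatewise multiplication.

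(a) $\mathcal L$ is a left $R$-module, with $x_{ij}(a)\phi_j=\phi_j\,(a\phi)_i$.

(b) Distinct elements of $\mathcal L$ have distance at least 1.

(c) The distance from $\phi$ to $\mathcal L$ tends to 0 as $\operatorname{def}(\phi)\to0$.

*Proof.* (a) Put $h^a_{ij}=\phi_j\cdot x_{ij}(a)\phi_j$. Applying $x_{ij}(a)x_{jk}(1)=x_{ik}(a)x_{jk}(1)x_{ij}(a)$ to $\phi_k$ gives $h^a_{ij}=h^a_{ik}$. Call this element $h^a_i$.

If $l\ne i$, choosing $j\notin\{i,k,l\}$ shows that $x_{kl}(b)$ fixes $h^a_i$. Applying $x_{ki}(b)x_{ij}(a)=x_{kj}(ba)x_{ij}(a)x_{ki}(b)$ to $\phi_j$ gives $x_{ki}(b)h_i^a=h_i^ah_k^{ba}$. So $a\phi:=h^a$ is linear and $b(a\phi)=(ba)\phi$. Additivity in $\phi$ is clear, and additivity in $a$ follows from the first Steinberg relation.

For (b) and (c), let $\varphi$ be any $\pm1$-valued element fixed by $S_{\{1\}}$. For nonzero $v\in\mathbb F_2^d$ put $\varphi_v=g\varphi$, where $g\in GL_d(\mathbb F_2)$ and $ge_1=v$. For independent $v,w$, let $B_{v,w}$ be the indicator of $\varphi_v\varphi_w\ne\varphi_{v+w}$. The number $\varepsilon(\varphi)=\tau(B_{v,w})$ does not depend on $v,w$.

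If $\varepsilon(\varphi)=0$, then $(\varphi_{e_i})_i$ is linear. Conversely, for a linear tuple, (2) gives $\phi_k=x_{1k}(1)x_{k1}(1)\phi_1$. Hence $\phi_k=(\phi_1)_{e_k}$ and $\varepsilon(\phi_1)=0$.

(b) Let $\varepsilon(\varphi)=0$ and $p=\Pr[\varphi=-1]$. Since $\varphi_v\varphi_w=\varphi_{v+w}$, Lemma 7 gives
$$p/2=\Pr[\varphi_v=\varphi_w=-1]\le p^2+p/100.$$
So $p=0$ or $p\ge0.49$. Apply this to $\varphi=\phi_1\phi_1'$, for which $\|\phi_1-\phi'_1\|_2^2=4p$.

(c) Let $\operatorname{def}(\phi)$ be small. By property (T), $\phi_1$ is close to the $S_{\{1\}}$-fixed element $\varphi=\operatorname{sign}E_{\{1\}}\phi_1$, where $\operatorname{sign}0=1$. The identities above show that $\phi_k$ is close to $\varphi_{e_k}$ and that $\varepsilon=\varepsilon(\varphi)$ is small. We correct $\varphi$ by majority vote, following [BLR].

For independent $t,w$ put
$$X_t(w)=\varphi_w\varphi_{w+t}=\varphi_t(1-2B_{t,w}),\qquad m_t=E_{\langle t\rangle}X_t(w),\qquad\varphi_t'=\operatorname{sign}m_t.$$
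The element $m_t$ does not depend on $w$, and the family $(\varphi'_t)$ is $GL_d(\mathbb F_2)$-equivariant. Markov's inequality gives $\Pr[\varphi'_t\ne\varphi_t]\le2\varepsilon$.

Put $\eta=\varepsilon+\sqrt\varepsilon/100$. Let $T$ be a plane containing $t$, and let $w,w'$ be independent modulo $T$. The product $X_t(w)X_t(w')$ equals 1 outside $B_{w,w'}$ and $B_{w+t,w'+t}$. The two corresponding planes meet $T$ trivially, so Lemma 7 gives
$$\|1-E_T[X_t(w)X_t(w')]\|_2\le4\eta.$$
Since $\langle t,w'\rangle\cap(T+\langle w\rangle)=\langle t\rangle$, it also gives $\|E_{T+\langle w\rangle}X_t(w')-m_t\|_2\le2\eta$. Therefore $\|1-m_tE_TX_t(w)\|_2\le6\eta$. Pointwise we have
$$E_T1_{X_t(w)\ne\varphi'_t}=\tfrac12\big(1-\varphi_t'E_TX_t(w)\big)\le1-m_tE_TX_t(w).$$

Now take $T=\langle u,v\rangle$. The identity $X_u(w)X_v(w+u)=X_{u+v}(w)$ bounds the indicator of $\varphi'_u\varphi'_v\ne\varphi'_{u+v}$ by a sum of three indicators of the kind just estimated. That indicator is fixed by $E_T$. Applying $E_T$ gives $\sqrt{\varepsilon(\varphi')}\le18\eta$.

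For $\varepsilon\le10^{-4}$ this yields $\varepsilon(\varphi')\le\varepsilon/2$. Iteration converges to an element with error 0 that differs from $\varphi$ with probability at most $4\varepsilon$. ∎

### 3.3 The extraction theorem

A PVM is a projective measurement. All our PVMs have finitely many nonzero projections.

**Theorem 9.** Let $(\mathcal N_n,\tau_n)$ be finite-dimensional tracial $C^*$-algebras. Let $\pi_n:\Gamma\to U(\mathcal N_n)$ satisfy $\|\pi_n(g)\pi_n(h)-\pi_n(gh)\|_2\to0$ for all $g,h$. Then there are PVMs $(P_\xi)_{\xi\in\widehat V}$ in $\mathcal N_n$ such that, for each $g\in S$ and $u\in V$,
$$\sum_\xi\|\pi_n(g)P_\xi-P_{g\xi}\pi_n(g)\|_2^2\to0,\tag{3}$$
$$\Big\|\pi_n(u)-\sum_\xi(-1)^{\xi(u)}P_\xi\Big\|_2^2\to0.\tag{4}$$

Note that (3) controls the entire functional $\xi$, although each hypothesis concerns only finitely many group elements.

*Proof.* **Step 1: reduction to a trivial commutant.** Let $\delta(\pi_n)$ be a sum of the squared multiplicativity errors with fixed positive summable weights. Let $\ell(\pi_n)$ be the infimum, over PVMs, of a similarly weighted sum of the errors in (3) and (4).

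The quantity $\ell$ is bounded, and it changes by $o(1)$ if each $\pi_n(g)$ changes by $o(1)$. For a direct sum, $\delta$ is the trace-weighted average over the summands, and $\ell$ is at most the corresponding average.

Suppose the theorem fails. Passing to a subsequence and then, by Markov's inequality, to simple summands, we may assume that the $\mathcal N_n$ are matrix algebras and $\ell(\pi_n)$ is bounded away from 0. Let $\pi$ be the resulting homomorphism into the ultraproduct along a free ultrafilter $\mathcal U$. From now on limits are along $\mathcal U$.

By Theorem ALT, $\pi(\Gamma)'=\prod_{\mathcal U}A_n$. Write $1=\sum_ip_{n,i}$ with the $p_{n,i}$ minimal projections of $A_n$. Each $\pi_n(g)$ asymptotically commutes with all unitaries of $A_n$, uniformly. By averaging and polar decomposition, we may therefore make it block diagonal for the $p_{n,i}$, with blocks $\pi_{n,i}(g)$.

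Property (T) gives a finite set $F\subset\Gamma$ and a constant $C$ such that, in the ultraproduct,
$$\|x-E_{\pi(\Gamma)'}x\|_2^2\le C\sum_{g\in F}\|[\pi(g),x]\|_2^2.$$
In block $i$, with its normalised trace $\operatorname{tr}$, put
$$\varepsilon_{n,i}=\max_{\|x\|\le1}\Big(\|x-\operatorname{tr}(x)1\|_2^2-C\sum_{g\in F}\|[\pi_{n,i}(g),x]\|_2^2\Big)\ge0.$$
Apply the inequality to the direct sum of the maximisers. Since $p_{n,i}$ is minimal, $E_{A_n}$ acts on block $i$ as the normalised trace. So the weighted average of the $\varepsilon_{n,i}$ tends to 0.

Use Markov's inequality again to pass to single blocks on which $\delta$ and $\varepsilon_{n,i}$ tend to 0 while $\ell$ does not. In the new ultraproduct, $\pi(\Gamma)'=\mathbb C$. It suffices to prove $\ell(\pi_n)\to0$ in this case.

**Step 2: an abelian algebra.** Theorem ALT for $K$ gives $\pi(K)'=\prod_{\mathcal U}B_n$. Averaging over $U(B_n)$ shows that its centre is $\mathcal Z=\prod_{\mathcal U}Z(B_n)$.

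Since $V$ is central in $K$, we have $\pi(V)\subset\mathcal Z$. Since $S$ normalises $K$, it acts on $\mathcal Z$ by conjugation. An $S$-fixed element of $\mathcal Z$ commutes with $\pi(\Gamma)$, so this action is ergodic. Thus Lemma 8 applies.

**Step 3: exact finite modules.** This step is modelled on an idea of Kun and Thom [KT]. Define $\operatorname{def}$ on the finite set of tuples of $\pm1$-valued elements of $Z(B_n)$, using conjugation by $\pi_n$.

By Lemma 8(c), choose $\varepsilon_0>0$ so that a tuple in $\mathcal Z$ with defect at most $\varepsilon_0$ lies within $1/10$ of $\mathcal L$. Then there are $\eta_n\to0$ such that every tuple in $Z(B_n)$ with defect at most $\varepsilon_0$ lies within $1/5$ of one with defect at most $\eta_n$. Otherwise a sequence of counterexamples would contradict the choice of $\varepsilon_0$.

Let $L_n$ be a maximal $1/2$-separated set of tuples with defect at most $\eta_n$. Every sequence of elements of the $L_n$ represents an element of $\mathcal L$. Conversely, each element of $\mathcal L$ lies within $1/5+1/2<1$ of such a sequence, so by Lemma 8(b) it is represented by that sequence. Separation makes the sequence unique modulo $\mathcal U$. Thus $\mathcal L$ is the set-theoretic ultraproduct of the finite sets $L_n$.

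Define addition on $L_n$, and the action of each generator of $R$, by evaluating the formulas of Lemma 8 in $\mathcal N_n$ and rounding to a nearest point of $L_n$. These operations induce those of $\mathcal L$. By Łoś's theorem, for $\mathcal U$-almost all $n$ they make $L_n$ an $\mathbb F_2$-vector space with linear operators. Since $R$ is free, $L_n$ is an $R$-module, and $\mathcal L$ is the ultraproduct of these modules.

**Step 4: the measurement.** For $m=(m^1,\dots,m^d)\in L_n^d$ put $\Phi(m)=\prod_i(m^i)_i\in Z(B_n)$. In the ultraproduct, $\Phi$ is an $S$-equivariant homomorphism by Lemma 8(a). Hence on $L_n^d$ it is a homomorphism, and is equivariant for each fixed $g\in S$, up to errors that tend to 0 uniformly in the arguments.

A Boolean function on a finite $\mathbb F_2$-vector space that fails the linearity test with probability $\varepsilon$ differs from some character on an $O(\varepsilon)$ fraction of points [BLR]. Apply this at each atom of $Z(B_n)$. We obtain a PVM $(P_\xi)$ with outcomes in $\widehat{L_n^d}$ such that $Z(m)=\sum_\xi(-1)^{\xi(m)}P_\xi$ satisfies $\mathbb E_m\|Z(m)-\Phi(m)\|_2^2\to0$. Writing $m=(m+m')+m'$ with $m'$ uniform makes the convergence uniform in $m$. By Parseval's identity,
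$$\sum_\xi\|\pi_n(g)P_\xi\pi_n(g)^*-P_{g\xi}\|_2^2=\mathbb E_m\|\pi_n(g)Z(m)\pi_n(g)^*-Z(gm)\|_2^2\to0.$$

For $c\in\mathcal C$, the Steinberg relations show that $\phi^c=(\pi(x_{ic}(1)))_{i\in I}$ is linear and that $a\phi^c=(\pi(x_{ic}(a)))_{i\in I}$. Representatives of the $\phi^c$ define module maps $R^{\mathcal C}\to L_n$, and hence equivariant maps $\widehat{L_n^d}\to\widehat V$. Push the PVM forward along these maps. This gives (4).

It also preserves (3), because for two PVMs the quantity $\sum_\xi\|P_\xi-Q_\xi\|_2^2=2-2\sum_\xi\tau_n(P_\xi Q_\xi)$ cannot increase when outcomes are merged. So $\ell(\pi_n)\to0$, a contradiction. ∎

## 4. Modules that certify a win

Fix $(H_N)$ as in Theorem 3. Let
$$\mathcal C=\{*,o,a_1,a_2\}\sqcup\Sigma_1\sqcup\Sigma_2,$$
where $\Sigma_j$ has three elements, one of which is called $q_j$. A *table* of length $N$ consists of strings $s_c\in\{0,1\}^N$ for $c\neq*$, indexed from 0, with $s_o=10\cdots0$. It is *winning* if $H_N$ accepts the answers $s_{a_1},s_{a_2}$ to the questions $s_{q_1},s_{q_2}$.

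Fix a deterministic counter machine [Min] with counters $1,\dots,r$ and a one-way read-only tape with tracks $c\ne*$. It starts at position 0 with all counters zero. It moves to the first position $N>0$ carrying a 1 on track $o$, and decides whether positions $0,\dots,N-1$ form a winning table. It never decrements a zero counter.

After every increment, insert a zero test of that counter which rejects if the counter is zero. This does not change the outcome of any run.

Let $R$ be free on the symbols
$$t,\ \bar t,\ \Delta,\ \iota,\ f,\qquad m_c\ \ (c\ne*),\qquad t_i,\ \bar t_i,\ z_i\ \ (0\le i\le r),$$
together with a symbol $Q_\sigma$ for each machine state $\sigma$. Put $e=\Delta z_0z_1\cdots z_r$. Label the edges of the machine's control graph as follows:

- a head move by $t$;
- an increment or decrement of counter $i$ by $t_i$ or $\bar t_i$;
- the branches "bit 1" and "bit 0" on track $c$ by $m_c$ and $1+m_c$;
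- the branches "zero" and "nonzero" for counter $i$ by $z_i$ and $1+z_i$.

Consider the following conditions on an $R$-module $M$ with marked vectors $(v_c)_{c\in\mathcal C}$. Write $v=ev_*$.

**(M1)** As operators on $M$, $\bar t=t^{-1}$ and $\bar t_i=t_i^{-1}$. Elements of different families among $\{t,m_c:c\ne*\},\{t_0,z_0\},\dots,\{t_r,z_r\}$ commute. The operator $\Delta$ commutes with $tt_0$ and with each $m_c$. Also $\iota t=t\iota$ and $f\iota e=f\iota$.

**(M2)** As operators on $M$, $Q_{\rm reject}=0$, and $Q_{\sigma'}TQ_\sigma=TQ_\sigma$ for each edge $\sigma\to\sigma'$ with label $T$.

**(M3)** $tv_*=v_*$, and $v_c=\iota m_cv_*$ for $c\ne*$. Also $z_iv=m_ov=Q_{\rm start}v=v$.

**(M4)** $eM\subseteq\mathbb F_2v$.

**The standard module of a table.** For each $N$ fix a multiple $N'$ of $N$ exceeding all counter values reached on tables of length $N$. Let $M=U\oplus M'$. Here $U$ has basis $[l,k]$, with $l\in\mathbb Z_N$ and $k=(k_0,\dots,k_r)\in\mathbb Z_{N'}^{r+1}$. The space $M'$ has basis $\{\delta_l:l\in\mathbb Z_N\}\cup\{w\}$.

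On $U$, the operators $t$ and $t_i$ add 1 to $l$ and $k_i$ respectively. The operators $m_c,z_i,\Delta$ are the coordinate projections defined by $s_c(l)=1$, by $k_i=0$, and by $l\equiv k_0\pmod N$. The operator $Q_\sigma$ projects onto the configurations, with $k_0=0$, in which the run on the periodically extended table visits $\sigma$. Put $\iota[l,k]=1_{k=0}\,\delta_l$ and $fU=0$.

On $M'$, put $t\delta_l=\delta_{l+1}$, $tw=w$, $f\delta_l=1_{l=0}\,w$ and $fw=0$. The $t_i$ act as the identity, and $m_c,z_i,\Delta,\iota,Q_\sigma$ act as zero. Barred symbols act as inverses throughout.

Finally, put $v_*=\sum_l[l,0]$ and $v_c=\sum_ls_c(l)\delta_l$. Then $e$ is the projection onto $v=[0,0]$. For a winning table, (M1)–(M4) hold by inspection. The vector space $M$ and the submodule $M'$ depend only on $N$.

**Lemma 10.** Let $M$ be any finite marked module satisfying (M1)–(M4), with $w:=fv_o\ne0$. Then there are bits $s_c(l)$ such that
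$$f\bar t^{\,l}v_c=s_c(l)\,w\qquad(c\ne*,\ l\ge0).$$
There is a least $N>0$ with $s_o(N)=1$, and the bits with $l<N$ form a winning table.

*Proof.* By (M1), the operator $m_{c,l}=t^{-l}m_ct^l=(tt_0)^{-l}m_c(tt_0)^l$ commutes with $e$. By (M4), $m_{c,l}v=e\,m_{c,l}v_*=s_c(l)v$ for some bit $s_c(l)$. Hence
$$f\bar t^{\,l}v_c=f\iota\,m_{c,l}v_*=f\iota e\,m_{c,l}v_*=s_c(l)\,f\iota v.$$
Taking $c=o$ and $l=0$ shows that $s_o(0)=1$, $w=f\iota v$ and $v\ne0$. Since $t$ has finite order, $s_o$ is periodic, so $N$ exists.

Run the machine on the tape $(s_c)$. To a configuration with state $\sigma$, head position $l$ and counter values $k_i$, attach the nonzero vector $y=t^l\prod_it_i^{k_i}v$. We show by induction along the run that $Q_\sigma y=y$. This holds at the start. By (M2), it suffices to check that the label of the edge taken sends $y$ to the next attached vector.

This is clear for moves, increments and decrements. For tape tests, $m_cy=s_c(l)y$. For zero tests with $k_i=0$, we have $z_iy=y$.

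For a zero test with $k_i>0$, consider the moment just after counter $i$ first reached the value $k_i$. There the edge labelled $z_i$ led to rejection. By the induction hypothesis and (M2), $z_i$ annihilated the vector attached at that moment. Cancelling the other invertible factors gives $z_it_i^{k_i}v=0$. Hence $z_iy=0$, as required.

Since $Q_{\rm reject}=0$, the run does not reject. The machine halts, so it accepts. ∎

## 5. The five-player game

The players are $A,A',B_1,B_2,D$. Give them the column sets
$$\mathcal C_A=\mathcal C_{A'}=\mathcal C,\qquad\mathcal C_{B_j}=\{o,a_j\},\qquad\mathcal C_D=\{o\}\cup\Sigma_1\cup\Sigma_2.$$
We use matrices over $R$ indexed by $I\cup J\cup\mathcal C$. Let $\Lambda_p$ be the image of $\Gamma(\mathcal C_p)$ under $x_{ij}(a)\mapsto e_{ij}(a)$.

Let $\Theta_j$ be generated by the $e_{cc'}(a)$ with $c\in\Sigma_j$, $c'\in(\Sigma_j\cup\{o\})\setminus\{c\}$ and $a\in\mathbb F_2[\bar t]$. It is a quotient of $\mathbb F_2[\bar t]^3\rtimes\mathrm{St}_3(\mathbb F_2[\bar t])$, so it has property (T). Put $\Lambda^+=\Lambda_D\rtimes(\Theta_1\times\Theta_2)$.

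**The honest state.** Fix $N$, and let $M\supset M'\ni w$ be the standard spaces. The state is the tensor product of two parts.

- The *seed part* is the uniform superposition over all strings $(s_c)_{c\in\Sigma_1\cup\Sigma_2}$. The players $A,A',D$ each hold a copy of all these strings. Player $B_j$ holds a copy of those with $c\in\Sigma_j$.
- The *hash part* is the uniform superposition over all $\xi\in\widehat{M^{I\cup J}}$ with $\xi_i(w)=1$ for some $i\in I$. The players $A,A'$ each hold $\xi$. The other three each hold its restriction to $(M')^{I\cup J}$.

Writing $\mathbf v$ for the column of marked vectors, let block matrices act by
$$\begin{pmatrix}g&u\\0&\theta\end{pmatrix}:\ |\xi,\mathbf v\rangle\longmapsto(-1)^{(g\xi)(u\mathbf v)}\,|g\xi,\theta\mathbf v\rangle.\tag{5}$$
This is a representation. The block $\theta$ changes only the seed strings. The block $g$ preserves the subspace $(\mathbb F_2w)^I$, and hence the condition defining the hash part.

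Player $D$ can apply (5) to his registers for every element of $\Lambda^+$, because he holds the seeds and the action on $M'$ depends only on $N$. He always uses these operators.

There are two kinds of *honest experiment*.

**Seed mode.** Every player has the group $\Lambda^+$. The players $A,A'$ use the module structure on $M$ of some fixed table. Player $A$ applies (5), reading the seed columns from her register. The players $A',B_1,B_2$ apply (5) to their registers with the sign omitted. The signs of $A$ and $D$ cancel, which gives:

**(H1)** The state is fixed when all five players apply the same $\gamma\in\Lambda^+$. For $\gamma\in\Theta_j$, the operator of $B_{3-j}$ is the identity.

**Main mode.** A winning table is fixed, and the seed registers are in the corresponding basis state. Each player $p\ne D$ has the group $\Lambda_p$ and applies (5) for the standard module of this table. Player $B_j$ needs to know only $s_{a_j}$ to do so. Again two signs cancel, which gives:

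**(H2)** Let $\gamma\in\Lambda_p$ and $p'\in\{A,A'\}\setminus\{p\}$. The state is fixed when $p$ and $p'$ apply $\gamma$ and the other three players apply its block-diagonal part.

**The game.** A *context* is a finite subgroup whose elements all square to 1. Enumerate the contexts of each player's group in each mode, using the same enumeration for $D$ in both modes. In the game $G[k]$:

1. The referee chooses a mode uniformly and tells it to everyone **except $D$**.
2. Each player receives an independent uniform context among the first $k$ in their list, and answers with a character of it.
3. The players win if their answers have positive probability when these contexts are measured in some honest experiment of that mode, for some $N$.

**Lemma 11.** For all $k,n,N$ we have $\omega^*(G[k]^{\otimes n})\ge\omega(H_N^{\otimes n})$.

*Proof.* The players share $n$ copies of the honest state. Player $D$ measures each copy honestly. The others do so in the seed-mode instances, which are therefore won.

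Let $n'$ be the number of main-mode instances. The players $A,A',B_1,B_2$ know which these are, and measure their seed registers there. The strings $s_{q_1},s_{q_2}$ form uniform questions for $H_N^{\otimes n'}$.

Using a fixed optimal deterministic strategy, $B_j$ computes his answers $s_{a_j}$, and $A,A'$ compute the answers of both sides. With probability $\omega(H_N^{\otimes n'})\ge\omega(H_N^{\otimes n})$, all the resulting tables are winning. In that case the players carry out an honest main-mode experiment in each of these instances, and win. ∎

## 6. Soundness

To prove Theorem 3, it remains to show that $\omega^*(G[k])<1$ for some $k$. Suppose not. Then there is a sequence of finite-dimensional projective strategies, with pure states $\psi$, that passes every fixed question whp. We suppress the sequence index and write $\approx$ for an error tending to 0. We will obtain strategies for the games $H_N$ with success probability tending to 1.

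We first record a standard way to pass from states to traces. Write $\|X\|_\rho^2=\operatorname{Tr}(\rho X^*X)$.

**Lemma 12.** Consider a sequence of density matrices $\rho$ and countably many sequences of unitaries $U$ with $\|[U,\rho]\|_1\to0$. There are unital $*$-subalgebras $\mathcal N$, density matrices $\rho'$ in their centres, and unitaries $U'\in\mathcal N$ such that $\|\rho-\rho'\|_1\to0$ and $\|U-U'\|_\rho\to0$ for each $U$.

*Proof.* We may assume that $\rho$ has positive eigenvalues $\lambda_a$. In its eigenbasis, (1) and Cauchy–Schwarz give $\sum_{a,b}|U_{ab}|^2|\lambda_a-\lambda_b|\to0$.

Group the numbers $\log\lambda_a$ into intervals of length $\eta\le1$ with a uniformly random offset. Then
$$\lambda_b\Pr[a,b\text{ are separated}]\le2|\lambda_a-\lambda_b|/\eta.$$
Let $\eta\to0$ slowly. For suitable offsets, the off-block part of each $U$ tends to 0 in $\|\cdot\|_\rho$. Let $\mathcal N$ be the block-diagonal algebra, and let $\rho'$ be $\rho$ averaged within blocks. Take $U'$ from the polar decomposition of the block-diagonal part of $U$. ∎

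Thus $\tau=\operatorname{Tr}(\rho'\,\cdot)$ is a trace on $\mathcal N$, and it agrees asymptotically with $\rho$ on bounded sequences. Since each $U'$ commutes with $\rho'$, every fixed word in the $U$ is asymptotic to the same word in the $U'$.

### Step 1. Each player has an approximate representation

Fix a player $p$, and consider the main-mode measurements if $p\ne D$. For $\gamma$ in a context $X$, let $O(\gamma,X)$ be the $\pm1$-observable obtained by evaluating the answer at $\gamma$.

By (H2), or by (H1) when $p=D$, we have $O(\gamma,X)\psi\approx U_\gamma\psi$. Here $U_\gamma$ is a product of observables of the other players and does not depend on $X$. Hence $O(\gamma,X)$ asymptotically commutes with the reduced state of $p$, and it is asymptotically independent of $X$ on that state.

Lemma 12 now gives unitaries $\pi_p(\gamma)$ in a finite-dimensional tracial algebra of player $p$. They satisfy $\pi_p(\gamma)\pi_p(\gamma')\approx\pi_p(\gamma\gamma')$ for commuting involutions $\gamma,\gamma'$. This yields all the Steinberg relations except the nontrivial commutator relation.

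That relation follows from the Mermin–Peres magic square. Given $e_{ij}(a)$ and $e_{jl}(b)$ with $i\in I\cup J$ and $i\ne l$, choose $j'\notin\{i,j,l\}$ in the same block, $I$ or $J$, as $i$. Put
$$X_1=e_{ij}(a),\quad Z_1=e_{jl}(b),\quad X_2=e_{ij'}(a),\quad Z_2=e_{j'l}(b),\quad Y=e_{il}(ab).$$
Elements with different subscripts commute, $Y$ commutes with all four, and
$$(X_2Z_1)(Z_2X_1)=Y\,\big((X_1X_2)(Z_1Z_2)\big).$$
Each multiplication here is of two commuting involutions, so the identity holds asymptotically for the images under $\pi_p$. Cancelling the images of $X_2$ and $Z_2$ gives $[\pi_p(X_1),\pi_p(Z_1)]\approx\pi_p(Y)$.

Theorem 9 therefore applies to $\Gamma(\mathcal C_p)$. It gives each player a PVM $P^p$, with outcome $\xi^p$ in the dual of $(R^{\mathcal C_p})^d$. We write $v_c$ for the basis vectors of $R^{\mathcal C_p}$.

### Step 2. The outcomes describe a winning table

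Measure all five PVMs on $\psi$. For an elementary generator $g$ of $S$, (H2) gives $\bigotimes_p\pi_p(g)\psi\approx\psi$. Using (3) for one player at a time, we get
$$\sum_{(\xi^p)}\Big\|\bigotimes_pP^p_{g\xi^p}\,\psi-\bigotimes_p\pi_p(g)P^p_{\xi^p}\,\psi\Big\|^2\to0.$$
So the joint law of the outcomes is almost invariant.

For $p\neq A$ and $c\in\mathcal C_p$, (H2) for $e_{1c}(1)$ and (4) give $\xi^p_1(v_c)=\xi^A_1(v_c)$ whp. Apply Lemma 6(b) to the difference of the two outcomes on the columns $\mathcal C_p$. We obtain
$$\xi^p\text{ is the restriction of }\xi^A\text{ to the columns }\mathcal C_p,\quad\text{whp}.\tag{6}$$

Write $\xi=\xi^A$ and $M=R^{\mathcal C}/\mathrm{Null}(\xi)$. By Lemma 6(a), $M$ is finite whp. We claim that it satisfies (M1)–(M4) whp. These are finitely many conditions of two forms.

*Conditions $m=0$, where $m=\sum_cb_cv_c$.* Put $u_m=\prod_ce_{1c}(b_c)$. Its honest operator is the identity, so (4) gives $\xi_1(m)=0$ whp. Apply Lemma 6(b).

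*Conditions $aM\subseteq\mathbb F_2m$.* These include the operator identities, for which $m=0$. The involution $g=e_{12}(a)$ commutes with $u_m$. In an honest experiment it fixes every basis vector on which $u_m$ has sign $+1$. Hence
$$\|(\pi_A(g)-1)\Pi\|_2\to0,\qquad\text{where }\ \Pi=\sum_{\xi_1(m)=0}P^A_\xi.$$
With (3), this gives $\sum_{\xi_1(m)=0}\|P^A_\xi-P^A_{g\xi}\pi_A(g)\|_2^2\to0$. A term with $g\xi\ne\xi$ is at least $\tau(P^A_\xi)$. So whp $\xi_1(m)=0$ implies $g\xi=\xi$, which means $\xi_1(aR^{\mathcal C})=0$. Apply Lemma 6(c). This proves the claim.

In an honest experiment, the commuting involutions $e_{io}(f)$, $i\in I$, never all have outcome $+1$. So whp $\xi_i(fv_o)=1$ for some $i$. In particular $fv_o\neq0$ in $M$.

Now *decode* any outcome $\xi^p$ as follows. Let $i$ be least with $\xi^p_i(fv_o)=1$, and put $s_c(l)=\xi^p_i(f\bar t^{\,l}v_c)$. Let $N>0$ be least with $s_o(N)=1$, and write $s_c(\xi^p)\in\{0,1\}^N$ for the first $N$ bits. Both $i$ and $N$ depend only on column $o$. Call that column *regular* if they exist.

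By Lemma 10 and (6), the following holds whp:

**(7)** The outcomes $\xi^D,\xi^{B_1},\xi^{B_2}$ have the same regular column $o$, and $H_N$ accepts the answers $s_{a_1}(\xi^{B_1}),s_{a_2}(\xi^{B_2})$ to the questions $s_{q_1}(\xi^D),s_{q_2}(\xi^D)$.

### Step 3. The measurement of $D$ respects the seed symmetries

Let $\theta$ be an elementary generator of $\Theta_j$. It acts on $D$'s outcomes by $(\theta\xi)(u)=\xi(u\theta)$. Step 1 also covers the commutators of $\theta$ with the $e_{ic}(a)$. Thus $\pi_D(\theta)$ asymptotically commutes with $\pi_D(g)$ for $g\in S$, and
$$\pi_D(\theta)\pi_D(u)\pi_D(\theta)^*\approx\pi_D(u\theta^{-1})\qquad(u\in V).$$
Hence the PVM $P'_\xi=\pi_D(\theta)^*P^D_{\theta\xi}\pi_D(\theta)$ also satisfies (3) and (4).

Consider the probability law $\tau(P^D_\xi P'_{\xi'})=\|P^D_\xi P'_{\xi'}\|_2^2$ on pairs $(\xi,\xi')$. It is almost invariant under $S$ by (3). By (4), $\xi_1(v_c)=\xi'_1(v_c)$ whp for each $c$. Lemma 6(b) for $\xi+\xi'$ gives $\xi=\xi'$ whp. Equivalently,
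$$\sum_\xi\|\pi_D(\theta)P^D_\xi-P^D_{\theta\xi}\pi_D(\theta)\|_2^2\to0.$$

Let $\rho_\xi$ be the unnormalised state of $B_1B_2$ when $D$ obtains $\xi$. Since $D$ uses the same measurements in both modes, (H1) gives
$$(\pi_D(\theta)\otimes U_{AA'}\otimes U_\theta)\psi\approx\psi,$$
where $U_{AA'}$ is a unitary of $A,A'$ and $U_\theta$ is a unitary of $B_j$ alone. Combine the last two displays and trace out $A,A',D$. This gives
$$\sum_\xi\|\rho_{\theta\xi}-U_\theta\rho_\xi U_\theta^*\|_1\to0.\tag{8}$$

### Step 4. A strategy for $H_N$

This step uses Uhlmann's theorem as in [JPY]. Split $D$'s outcome as $(\kappa,\alpha_1,\alpha_2)$ according to the columns $o,\Sigma_1,\Sigma_2$. The group $\Theta_j$ changes only $\alpha_j$, in a way that depends only on $\kappa$ and $\alpha_j$.

Regard $\sqrt{\rho_\xi}$ as a vector of $B_1\bar B_1\otimes B_2\bar B_2$ that purifies $\rho_\xi$. Put
$$\Phi_\kappa=\sum_{\alpha_1,\alpha_2}|\alpha_1\rangle|\alpha_2\rangle\otimes\sqrt{\rho_{\kappa,\alpha_1,\alpha_2}}.$$
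This is a finite-dimensional bipartite vector whose side $j$ consists of $\alpha_j$, $B_j$ and $\bar B_j$. We have $\sum_\kappa\|\Phi_\kappa\|^2=1$.

Let $\Pi_\alpha$ be the projection onto $\alpha_1=\alpha$. Let $\mu_{\kappa,\alpha}$ be the marginal of $\Pi_\alpha\Phi_\kappa$ on side 2. For a generator $\theta$ of $\Theta_1$, the unitary $U_\theta\otimes\bar U_\theta$ acts on side 1. So (8) and (1) give
$$\sum_{\kappa,\alpha}\|\mu_{\theta(\kappa,\alpha)}-\mu_{\kappa,\alpha}\|_1\to0.$$

By (1), the family $(\sqrt{\mu_{\kappa,\alpha}})$ is an almost invariant unit vector for the action of $\Theta_1$ that permutes the indices. By property (T), it is close to a family that is constant on finite orbits and zero on infinite ones. Using (1) again, the infinite orbits have total weight $o(1)$, and
$$\sum_\kappa\sum_{O}\sum_{\alpha\in O}\Big\|\mu_{\kappa,\alpha}-\frac1{|O|}\sum_{\alpha'\in O}\mu_{\kappa,\alpha'}\Big\|_1\to0.$$
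Here $O$ ranges over the finite orbits for the given $\kappa$.

Put $\Pi_O=\sum_{\alpha\in O}\Pi_\alpha$. Then $\sum_{\alpha'\in O}\mu_{\kappa,\alpha'}$ is the side-2 marginal of $\Pi_O\Phi_\kappa$. Uhlmann's theorem gives unitaries $U_{\kappa,\alpha}$ on side 1 such that the contractions
$$T_1=\sum_\alpha|\alpha\rangle\otimes\Pi_\alpha,\qquad T_1'=\sum_O\sum_{\alpha\in O}|O|^{-1/2}|\alpha\rangle\otimes U_{\kappa,\alpha}\Pi_O$$
satisfy $\sum_\kappa\|(T_1-T_1')\Phi_\kappa\|^2\to0$. Define $T_2,T_2'$ symmetrically. They act on the other side, so
$$\sum_\kappa\|(T_1\otimes T_2-T_1'\otimes T_2')\Phi_\kappa\|^2\to0.\tag{9}$$

Let $\kappa$ be regular, with decoded length $N$. On every finite $\Theta_j$-orbit, the decoded string $s_{q_j}$ is exactly uniform. Indeed, $e_{q_jo}(\bar t^{\,k})$ adds to it the vector $(s_o(l+k))_{0\le l<N}$. For $k=1,\dots,N$, this vector has its first 1 at position $N-k$. These vectors therefore span $\mathbb F_2^N$.

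Now define an entangled strategy for $H_N$. The players share $\Phi_\kappa/\|\Phi_\kappa\|$, and player $j$ acts as follows.

1. Measure the orbit $O_j$ of $\alpha_j$.
2. Choose $\alpha$ uniformly among the points of $O_j$ whose string $s_{q_j}$ equals the question received.
3. Apply the corresponding unitary $U_{\kappa,\alpha}$ of side $j$.
4. Measure $P^{B_j}$ and answer with the decoded string $s_{a_j}$.

If the orbit is infinite, or decoding does not give a string of length $N$, the player answers arbitrarily.

The questions of $H_N$ are independent and uniform. So, given the orbits, the two chosen points are independent and uniform on them. On finite orbits the strategy therefore has exactly the statistics of $(T_1'\otimes T_2')\Phi_\kappa$.

On the other hand, the vectors $(T_1\otimes T_2)\Phi_\kappa$ reproduce the joint law of $\xi^D,\xi^{B_1},\xi^{B_2}$. By (7) and (9), the success probability, summed over regular $\kappa$ with weights $\|\Phi_\kappa\|^2$, tends to 1. This contradicts $\sup_N\omega^*(H_N)<1$.

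Hence $\omega^*(G[k])<1$ for some $k$. Together with Lemma 11, this proves Theorem 3 and therefore Theorem 1. ∎

## 7. Scope

Adding idle players extends Theorem 1 to every number of players from five on. The cases of three and four players remain open.

The question distribution of $G$ is a mixture of two product distributions. For a single product distribution, exponential decay holds [CWY].

The soundness proof uses compactness, so it gives no explicit bound on the size of $G$ or on $1-\omega^*(G)$. It also uses finite dimensionality, through Theorem ALT. It does not decide the corresponding question for commuting-operator strategies, or the conjecture of exponential decay for classical multiplayer games.
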